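\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\fA}{{\sf A}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\cM}{{\mathscr M}}
\newcommand{\cP}{{\mathscr P}}
\newcommand{\cQ}{{\mathscr Q}}
\newcommand{\cC}{{\mathscr C}}
\newcommand{\cG}{{\mathscr G}}
\newcommand{\cR}{{\mathscr R}}
\newcommand{\cT}{{\mathscr T}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{{\rm id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

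\title{Dynamical alternating groups and W$^*$-superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a nonelementary hyperbolic group, or more generally a nonamenable weakly amenable biexact group. We prove that the alternating group of every free minimal action of $\Gamma$ on the Cantor set with an invariant Borel probability measure is W$^*$-superrigid. Its II$_1$ factor consequently determines the action up to continuous orbit equivalence. We show moreover that this factor has trivial fundamental group. The main device is a localization theorem which reconstructs the clopen subsets of the Cantor set from the rigid stabilizers by von Neumann algebraic means.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the structure of a countable group $G$ can disappear in the passage to its von Neumann algebra $\sL G$. By Connes's theorem \cite{Con76}, all infinite amenable ICC groups produce the same II$_1$ factor. At the other extreme are the {\it W$^*$-superrigid} groups, those $G$ for which $\sL G\cong\sL K$ implies $G\cong K$ for every group $K$. The first examples were found among generalized wreath products by Ioana, Popa, and Vaes \cite{IPV13} using Popa's deformation/rigidity theory. Later ones include left-right wreath products \cite{BV14}, wreath-like products with property (T) \cite{CIOS23}, and very recently the mapping class groups of closed surfaces of genus at least three \cite{CFS26}.

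Cantor dynamics has its own reconstruction theory. Giordano, Putnam, and Skau showed that a minimal homeomorphism is determined up to flip conjugacy by its topological full group \cite{GPS99}. For a topologically free minimal action $\Gamma\curvearrowright X$ of an arbitrary countable group, Nekrashevych's alternating group $\fA(\Gamma,X)$ is a simple group which determines the action up to continuous orbit equivalence \cite{Rub89,Mat15,Nek19,Li18}. One would like to know how much of the dynamics is still visible in $\sL\fA(\Gamma,X)$. For $\Gamma=\mathbf{Z}$ nothing is, since the alternating group is amenable \cite{JM13}. For amenable $\Gamma$, Kerr and Tucker-Drob proved that the factor has property Gamma, and they used entropy to distinguish uncountably many nonamenable examples as groups \cite{KT23}. Kerr and Petrakos then showed that these factors are McDuff \cite{KP23}, which rules out W$^*$-superrigidity.

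In this paper we show that when $\Gamma$ is negatively curved the factor remembers everything. Suppose that $\Gamma$ is nonamenable, weakly amenable, and biexact. This covers nonelementary hyperbolic groups, lattices in rank one simple Lie groups with finite center, and non-Abelian limit groups (see Lemma~2.4 of \cite{PV14}). Let $\Gamma\curvearrowright X$ be any free minimal action on the Cantor set with an invariant Borel probability measure. Every countably infinite group has such an action \cite{Ele21}. We prove in Theorem~\ref{T-main} that $\fA(\Gamma,X)$ is W$^*$-superrigid, and in fact that every isomorphism from its von Neumann algebra to a corner of a group factor is induced, up to unitary conjugacy, by a group isomorphism. The theorem applies more generally to each subgroup of the topological full group which is an amenable extension of the alternating group. This includes the whole topological full group when the action has comparison \cite{Li22}.

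It follows that $\sL\fA(\Gamma,X)$ is a complete invariant of continuous orbit equivalence for these actions (Corollary~\ref{C-coe}). For free groups it determines the rank, in contrast with the recently announced isomorphism of the free group factors \cite{OAI26}. Specializing to subshifts, we obtain continuum many finitely generated simple W$^*$-superrigid groups (Corollary~\ref{C-subshifts}).

As in \cite{IPV13}, we analyze the comultiplication of the unknown group $K$ in order to bound from below the largest $K$-Fourier coefficient of each element of $G$, at which point a criterion from \cite{IPV13,KV17} applies. The analysis has three steps.
\begin{enumerate}
\item We attach to each clopen set $U$ the projection on which the rigid stabilizer of $U$ is unbounded in the direction of $\Gamma$, and prove that this assignment is a Boolean homomorphism (Theorem~\ref{T-localization}). The relative strong solidity theorem of Popa and Vaes \cite{PV14} is the main external input. The lack of a comparison hypothesis is overcome by a concentration argument on discrete cubes (Lemma~\ref{L-cube}).
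\item The fibers of these projections commute with one another. They thus define a classical random map from $X$ to itself, which we show takes each point into a deterministic orbit (Lemma~\ref{L-orbit}).
\item If the law of this map were atomless, then resampling it conditionally on its values at many random points would witness the inner amenability of $\Gamma$ (Proposition~\ref{P-atom}). An atom yields the required bound.
\end{enumerate}
The idea of mapping a self-coupling to a space of symmetries comes from measure equivalence rigidity \cite{Fur99,Kid10}, and our couplings are a variant of the von Neumann couplings of \cite{IPR24}. The closest precedent that we know for the overall scheme is \cite{CFS26}, where curves play the role of our clopen sets and the bound is likewise extracted from a projection of finite trace. The use of commuting subgroups in (1) is in the spirit of \cite{Rub89,MS06}, and Lemma~\ref{L-not tight} adapts the small-at-infinity arguments of \cite{Oza04,BIP21}.

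\section{Dynamical alternating groups and castles}

Throughout, $\Gamma\curvearrowright X$ is a free minimal action of a countably infinite group on the Cantor set. Partitions of clopen sets are understood to be finite and clopen. The {\it topological full group} $[[\Gamma\curvearrowright X]]$ consists of the homeomorphisms of $X$ which locally agree with elements of $\Gamma$. By freeness each of them has clopen support.

We call $a\in[[\Gamma\curvearrowright X]]$ a {\it $3$-cycle} if $a^3=\id$. There is then a clopen set $W$, called a {\it base}, such that $\supp a=W\sqcup aW\sqcup a^2W$. For a clopen set $V\subseteq W$, the {\it restriction} $a_V$ is the $3$-cycle with base $V$ which agrees with $a$ on $V\sqcup aV\sqcup a^2V$. The {\it alternating group} $\fA=\fA(\Gamma,X)$ is the normal subgroup generated by the $3$-cycles (see Section~2 of \cite{KT23}). It is simple, and it is finitely generated if $\Gamma$ is finitely generated and the action is expansive \cite{Nek19}.

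Fix a group $G$ with $\fA\subseteq G\subseteq[[\Gamma\curvearrowright X]]$. We write $G_x$ for the stabilizer of a point $x$, and $G_U$ for the {\it rigid stabilizer} of a clopen set $U$, i.e., the group of elements of $G$ supported in $U$.

\begin{lemma}\label{L-transitive}
Let $U\subseteq X$ be clopen.
\begin{enumerate}
\item Every bijection between finite subsets of $U$ which keeps each point in its $\Gamma$-orbit extends to an element of $\fA_U$.
\item Every nontrivial $g\in G$ has infinitely many conjugates under $\fA_U\fA_{U^c}$. In particular $G$ is ICC and $\fA$ has trivial centralizer in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $U$ is nonempty then it meets each orbit in an infinite set. The bijection in (1) thus extends to a permutation of a finite set $E\subseteq U$ which is even on each orbit. This is a product of cycles of length three within orbits, and each of these extends to a $3$-cycle with small base fixing the rest of $E$.

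For (2), take an $x$ with $gx\neq x$, say $x\in U$. For each $x'\in(\Gamma x\cap U)\setminus\{gx\}$ there is a $k\in\fA_U$ which fixes $gx$ and sends $x$ to $x'$. Then $kgk^{-1}x'=gx$, and so these conjugates are distinct.
\end{proof}

A {\it castle} on a clopen set $U$ is a partition of $U$ into {\it levels} $\gamma W_i$ for $\gamma\in E_i$ and $i=1,\dots,n$, where the $W_i$ are clopen and the $E_i\subseteq\Gamma$ are finite. The sets $E_ix$ for $x\in W_i$ are its {\it columns}. By subdividing the $W_i$ we can make any finite collection of locally constant functions constant on each level. Choices made inside the columns on the basis of such functions can therefore be made continuously, and we will do this without comment.

\begin{lemma}\label{L-castles}\leavevmode
\begin{enumerate}
\item For every $n\geq1$, each nonempty clopen set $U$ carries a castle whose columns have cardinality in $[n,2n)$.
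\item For every partition $\cP$ of $X$ there are $\delta>0$, integers $n_k\to\infty$, and castles $\cC_k$ on $X$ such that each column of $\cC_{k+1}$ is a union of columns of $\cC_k$, and each column $c$ of $\cC_k$ satisfies $n_k\leq|c|\leq3n_k$ and $|c\cap C|\geq\delta|c|$ for all $C\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a nonempty finite set $Ex\subseteq U$, choose a clopen neighborhood $W$ of $x$ such that the sets $\gamma W$ for $\gamma\in E$ are disjoint and lie in $U$. By minimality, $U\setminus EW$ can be partitioned into sets each of which is carried into $W$ by an element of $\Gamma$. Attaching each point to its image produces a castle on $U$ in which every column contains $Ex'$ for some $x'\in W$. Taking $|E|=n$ and cutting up the columns gives (1).

Taking $U=X$, with $Ex$ meeting every member of $\cP$ and $W$ small, gives a castle $\cC_0$ whose columns meet every member of $\cP$. Let $1/\delta$ bound their cardinalities. Given $\cC_{k-1}$, choose $n_k\geq k$ larger than all of its columns. Apply (1) to a clopen transversal in order to merge these columns into sets of size at least $n_k$, and then cut these sets into unions of columns of $\cC_{k-1}$ of size between $n_k$ and $3n_k$.
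\end{proof}

\begin{lemma}\label{L-fixed}
Let $\nu$ be an invariant Borel probability measure on $X$ and consider a unitary representation of $G$ on a separable Hilbert space. Then for $\nu^n$-a.e.\ $x=(x_1,\dots,x_n)$ every vector fixed by $G_x:=\bigcap_iG_{x_i}$ is fixed by $G$.
\end{lemma}

\begin{proof}
We may assume that there are no nonzero $G$-fixed vectors. Let $P_x$ be the projection onto the $G_x$-fixed vectors. As $\nu$ is atomless, for a.e.\ pair $(x,x')$ the $2n$ coordinates lie in distinct orbits, and then $G=G_xG_{x'}$ by Lemma~\ref{L-transitive}. Thus $P_xgP_{x'}=P_xP_{x'}$ for all $g\in G$, and averaging over $g$ gives $P_xP_{x'}=0$. It follows that $(\int P_x\,d\nu^n)^2=0$, and so $P_x=0$ a.e.
\end{proof}

\begin{lemma}\label{L-closed}
A random closed subset $F$ of $X$ with $G$-invariant law is almost surely either finite or equal to $X$.
\end{lemma}

\begin{proof}
Let $U$ be a nonempty clopen set. We can cover $X$ by finitely many sets $W$ each of which is the base of a $3$-cycle $a$ with $aW\subseteq U$. Fix one of these. For a partition $\cQ$ of $W$, let $g$ be uniformly distributed in the finite group $\prod_{V\in\cQ}\langle a_V\rangle$. If $F$ meets the supports of $n$ of the $a_V$, then $gF$ misses $U$ with probability at most $(2/3)^n$. When $F\cap\supp a$ is infinite, which is a condition preserved by $g$, the number $n$ tends to infinity as $\cQ$ becomes finer. By invariance we conclude that, almost surely, $F$ meets $U$ if it is infinite. As there are countably many $U$, the lemma follows.
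\end{proof}

\section{Tightness and couplings}

From now on we assume that $\Gamma$ is nonamenable, weakly amenable, and biexact, that $X$ carries an invariant Borel probability measure, and that $G/\fA$ is amenable. Weak amenability and exactness are only used through the results quoted in Lemma~\ref{L-tight}. Biexactness also supplies a map $\zeta:\Gamma\to\mathrm{Prob}(\Gamma)$ with $\|\zeta(s\gamma t)-\zeta(\gamma)t\|_1\to0$ as $\gamma\to\infty$ for all $s,t\in\Gamma$. For $f\in\ell^\infty(\Gamma)$ set $\tilde f(\gamma)=\int f\,d\zeta(\gamma)$, so that
\begin{equation}\label{E-small}
\tilde f(s\,\cdot\,t)-\widetilde{f(\cdot\,t)}\in c_0(\Gamma).
\end{equation}
Composing an atomless conjugation invariant mean with $f\mapsto\tilde f$ would produce a right invariant mean. Hence $\Gamma$ is not inner amenable.

Apart from ultrapowers, von Neumann algebras are assumed to have separable predual, and $\tau$ denotes the given tracial state. By a {\it graded algebra} we mean a von Neumann subalgebra $N$ of a tracial crossed product $\bar N=\bar N_0\rtimes\Gamma$ which is generated by $N_0:=N\cap\bar N_0$ together with a unitary $w_\gamma$ of degree $\gamma$ for each $\gamma\in\Gamma$. Let $e_\gamma$ be the projection of $L^2(N)$ onto $L^2(N_0)w_\gamma$ and put $e=e_{1_\Gamma}$. The basic construction $\hat N=\langle N,e\rangle$ is the commutant of the right action of $N_0$. A von Neumann subalgebra $P\subseteq qNq$ is {\it relatively amenable} if there is a $P$-central positive functional on $q\hat Nq$ which agrees with $\tau$ on $qNq$. This property holds for Abelian algebras and passes to subalgebras, to finite direct sums, and, by taking a weak$^*$ cluster point, to closures of increasing unions.

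A bounded subset of $N$ is {\it tight} if the expansion $a=\sum_\gamma e_\gamma(a)$ converges in $2$-norm uniformly on it. Fix a free ultrafilter $\omega$ and let $\cT\subseteq N^\omega$ be the von Neumann algebra generated by $N_0^\omega$ and the $w_\gamma$. Then $N\subseteq\cT$, and a bounded set is tight if and only if every sequence in it defines an element of $\cT$. In particular products of tight sets are tight.

\begin{lemma}\label{L-tight}
Let $N$ be graded, $q\in N$ a projection, and $\cG$ a group of unitaries in $qNq$ generating a von Neumann algebra $P$.
\begin{enumerate}
\item There is a projection $b=b(\cG)=b(P)\leq q$ in $N$ such that, for $a\in qN$, the set $\cG a$ is tight if and only if $a\in bN$. It commutes with the normalizer of $P$ in $qNq$, and the unit ball of $Pb$ is tight. It is unchanged if $N$ is enlarged by an embedding which preserves trace and degrees. If $b=0$ then some sequence in $\cG$ defines an element of $N^\omega$ orthogonal to $\cT$.
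\item If $b=0$ then $P'\cap qNq$ is relatively amenable. If in addition $P$ is relatively amenable, then so is the von Neumann algebra generated by its normalizer.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $N=\bar N$. Proposition~2.6 of \cite{Vae13} provides a projection $b$, depending only on $P$ and commuting with its normalizer, such that the unit ball of $Pb$ is tight and $g(q-b)\perp\cT$ for some sequence $g$ in $\cG$. If $\cG a$ is tight then $g(q-b)a=(q-b)ga$ both lies in $\cT$ and is orthogonal to it, and so $a\in bN$. Now let $N\subseteq N'$ preserve trace and degrees, and suppose that $b'\in N'$ has the stated property. The expectation $\E_N$ commutes with the $e_\gamma$, and so $\cG\E_N(b')$ is tight. Thus $\E_N(b')=b'\E_N(b')$, which gives $\|\E_N(b')\|_2=\|b'\|_2$ and hence $b'\in N$. This proves (1).

The condition $b=0$ means that $P$ does not intertwine into $\bar N_0$ in the sense of Popa \cite{Pop06}. For $N=\bar N$ the two assertions in (2) are therefore Lemma~5.2 of \cite{KV17} and Theorem~1.4 of \cite{PV14}, respectively. Relative amenability has the same meaning in $N$ and $\bar N$. Indeed the basis $(w_\gamma)$ identifies the two basic constructions with $N_0\ot\mathcal{B}(\ell^2\Gamma)\subseteq\bar N_0\ot\mathcal{B}(\ell^2\Gamma)$, and $\E_{N_0}\otimes\id$ restricts to $\E_N$ on $\bar N$.
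\end{proof}

The group $G$ will play two roles. To keep them apart we let $H\curvearrowright Z$ be a second copy of $G\curvearrowright X$. Let $B$ be a tracial von Neumann algebra and $\theta$ a homomorphism from $G$ to the unitary group of $B\ot\sL H$. On $\cM=B\ot\mathcal{B}(\ell^2H)$ we let $G$ act by $\Ad\theta$ and $H$ by $\sigma_h=\Ad(1\otimes\rho_h)$, where $\rho$ is the right regular representation. These actions commute, and $\cM^H=B\ot\sL H$.

\begin{definition}
We call $\theta$ a {\it coupling} if $\cM^G\cap\cM^H=\C$ and $\cM^G$ has a faithful normal $H$-invariant state.
\end{definition}

Until the end of Section~\ref{S-heights} we fix a coupling $\theta$ and an ergodic invariant Borel probability measure $\nu$ on $Z$, and we set
\[
N=B\ot(L^\infty(Z,\nu)\rtimes H).
\]
Give $B$ trivial degree and give $u_h1_E$ degree $\gamma$ when $h$ agrees with $\gamma$ on $E$. Then $N$ is graded. For $\bar N$ one replaces $H$ by the topological full group, and $w_\gamma=\sum_iu_{h_i}1_{E_i}$ where $\{E_i\}$ is a partition of $Z$ such that $h_i\in H$ agrees with $\gamma$ on $E_i$. Note that $L^\infty(Z)$ is central in $N_0$.

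Identify $L^2(N)$ with $L^2(B)\otimes\ell^2H\otimes L^2(Z)$ via $u_h\xi\mapsto\delta_h\otimes\xi$. Then $\hat N$ consists of the bounded measurable fields $(T_z)_{z\in Z}$ in $\cM$ such that $T_z$ is fixed by $H_z$ for a.e.\ $z$. Right multiplication by $L^\infty(Z)$ gives the scalar fields. An element $a\in N$ satisfies $\sigma_h(a_z)=a_{hz}$, and its conditional expectation onto $\cM^H$ is $\E(a)=\int a_z\,d\nu(z)$. Write $R_\gamma$ for right multiplication by $w_\gamma$, and for $f\in\ell^\infty(\Gamma)$ set $\iota(f)=\sum_\gamma f(\gamma)e_\gamma\in\hat N$. This operator commutes with $N_0$ and satisfies
\begin{equation}\label{E-iota}
w_\gamma\iota(f)w_\gamma^*=\iota(f(\gamma^{-1}\,\cdot)),\qquad R_\gamma^*\iota(f)R_\gamma=\iota(f(\cdot\,\gamma)).
\end{equation}

\begin{lemma}\label{L-nonamenable}\leavevmode
\begin{enumerate}
\item $\theta(G)'\cap\hat N$ consists of the scalar fields, and $\theta(G)'\cap N=\C$.
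\item There is no unital positive map $\Psi:\ell^\infty(\Gamma)\to\theta(\fA)'\cap\hat N$ satisfying $R_\gamma^*\Psi(f)R_\gamma=\Psi(f(\cdot\,\gamma))$ for all $f$ and $\gamma$.
\item No $\theta(G)$-central state on $\hat N$ is normal on $N$. Moreover $b(\theta(G))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L-fixed} to the representation of $H$ on the GNS space of the invariant state on $\cM^G$. We find that for a.e.\ $z$ every $H_z$-fixed element of $\cM^G$ is $H$-fixed, and hence scalar. Together with the ergodicity of $\nu$ this gives (1).

Given $\Psi$ as in (2), we can average it over $G/\fA$ with an invariant mean so that it takes values in the scalar fields. Integration against $\nu$ then gives a right invariant mean on $\Gamma$, a contradiction.

Suppose that $\varphi$ is a $\theta(G)$-central state on $\hat N$ which is normal on $N$. By (1) it restricts to $\tau$. Writing $\check f(\gamma)=f(\gamma^{-1})$, the formula
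\[
\langle\Psi(f)a,a'\rangle=\varphi(a\,\iota(\check f)\,a'^*),\qquad a,a'\in N,
\]
defines a unital positive map $\Psi:\ell^\infty(\Gamma)\to\mathcal{B}(L^2(N))$. Its image commutes with $\theta(G)$ and with the right action of $N_0$, and it is equivariant by \eqref{E-iota}. This contradicts (2).

Finally, $b(\theta(G))$ is $0$ or $1$ by (1). If it were $1$, then Popa's intertwining theorem \cite{Pop06} would give a nonzero positive $T\in\theta(G)'\cap\hat N$ of finite trace, and $\Tr(T\,\cdot)$ would be a normal $\theta(G)$-central functional.
\end{proof}

\begin{lemma}\label{L-not tight}
The image under $\theta$ of the set of all $3$-cycles is not tight.
\end{lemma}

\begin{proof}
By the previous two lemmas there are $g_n\in G$ such that $u=(\theta(g_n))_n$ is orthogonal to $\cT$. For $f\in\ell^\infty(\Gamma)$ let $\iota_\omega(f)$ be the compression of the ultrapower of $\iota(f)$ to $L^2(N^\omega)\ominus L^2(\cT)$. It vanishes for $f\in c_0(\Gamma)$ and commutes with $N_0^\omega$. By \eqref{E-small} and \eqref{E-iota}, $\iota_\omega(\tilde f)$ also commutes with each $w_\gamma$, and hence with $\cT$. Let $\Psi(f)\in\hat N$ be the weak limit along $\omega$ of $\theta(g_n)\iota(\tilde f)\theta(g_n)^*$, so that
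\[
\langle\Psi(f)\xi,\eta\rangle=\langle\iota_\omega(\tilde f)u^*\xi,u^*\eta\rangle,\qquad\xi,\eta\in N.
\]
By \eqref{E-small} and \eqref{E-iota} again, $R_\gamma^*\Psi(f)R_\gamma=\Psi(f(\cdot\,\gamma))$. If the lemma were false then $u^*\theta(a)u\in\cT$ for every $3$-cycle $a$, since conjugates of $3$-cycles are $3$-cycles. Then $\Psi(f)$ would commute with $\theta(\fA)$, contradicting Lemma~\ref{L-nonamenable}(2).
\end{proof}

\section{Rigid stabilizers}

For a clopen set $U\subseteq X$ define
\[
s(U)=1-b(\theta(G_U))\in N.
\]
In the model case $\theta(g)=1\otimes u_g$ this is $1_U$. In general $s$ is monotone and satisfies $\theta(g)s(U)\theta(g)^*=s(gU)$. The projection $s(U)$ commutes with $\theta(G_U)$ and with $\theta(G_U)'\cap N$. In particular $s(U)$ and $s(V)$ commute if $U$ and $V$ are nested or disjoint. For a partition $\cP$ of $X$ set
\[
G_\cP=\prod_{C\in\cP}G_C,\qquad r_\cP=\prod_{C\in\cP}(1-s(C)).
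\]
Then $\theta(G_\cP)r_\cP$ is tight, and $r_\cP$ increases as $\cP$ is refined. The aim of this section is to show that $r_\cP$ is always zero. For a sequence $a=(a_n)$ in $G$ we write $\theta(a)$ for the corresponding unitary in $N^\omega$.

\begin{lemma}\label{L-bounded}
Suppose that $\sup_\cP r_\cP=1$ and let $E\subseteq\Gamma$ be finite. Then the set of $\theta(a)$ for $3$-cycles $a$ with $ax\in Ex$ for all $x\in X$ is tight.
\end{lemma}

\begin{proof}
Split a base of $a$ according to the elements of $\Gamma$ which implement $a$ and $a^2$ on it, and according to a sufficiently fine partition of $X$ depending only on $E$. This expresses $a$ as a product of boundedly many restrictions of $3$-cycles from a fixed finite list. It is thus enough to fix a $3$-cycle $c$ with base $W$ and show that the set of $\theta(c_V)$ for clopen $V\subseteq W$ is tight.

Let $\cP$ be a partition of $X$. On each nonempty set $C\cap W$ with $C\in\cP$ take a castle whose columns have size $3$, $4$, or $5$. Enumerating the points of each column, we partition $W$ into clopen sets $W_1,\dots,W_5$, where $W_i$ is the base of a $3$-cycle $d_i$ which is supported in $W$ and preserves the columns. All restrictions of $d_i$ belong to $G_\cP$. Let $h_i$ exchange $cx$ with $d_ix$ and $c^2x$ with $d_i^2x$ for $x\in W_i$, and fix all other points. This is a product of two $3$-cycles, and
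\[
c_V=\prod_{i=1}^5h_i\,(d_i)_{V\cap W_i}\,h_i .
\]
The $h_i$ do not depend on $V$, and so $\theta(c_V)$ is within $5\|1-r_\cP\|_2$ of a tight set. As $\cP$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{L-cube}
Suppose that $\sup_\cP r_\cP=1$. Let $a=(a_n)$ be a sequence of $3$-cycles and $\cP$ a partition of $X$. Then $\theta(a)$ is within $3\|1-r_\cP\|_2$ of $\cT$ in $2$-norm.
\end{lemma}

\begin{proof}
Write $r=r_\cP$ and take $\delta$, $n_k$, and $\cC_k$ as in Lemma~\ref{L-castles}(2). For a clopen set $U$ let $d_k(U)$ be the largest proportion of a column of $\cC_k$ which lies in $U$. This is subadditive in $U$ and decreasing in $k$. Fix a base $W_n$ for $a_n$, let $L_n$ be the Abelian group generated by the restrictions of $a_n$, and put $L=\prod_nL_n$. For $c=(c_n)\in L$ define
\[
\ell(c)=\inf_k\lim_{n\to\omega}d_k(\supp c_n).
\]
Then $\ell$ is symmetric and subadditive.

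We first show that
\begin{equation}\label{E-short}
r\theta(c)r\in\cT\quad\text{whenever }\ell(c)<\delta/7 .
\end{equation}
Fix a $k$ such that $d_k(\supp c_n)<\delta/7$ for $\omega$-almost every $n$, and consider such an $n$. For each $x$ in a base of $c_n$ and $i=0,1,2$, choose two points $y_i(x)$ and $y_i'(x)$ which lie in the $\cC_k$-column of $x$ and in the same member of $\cP$ as $c_n^ix$. Each column meets each member of $\cP$ in at least seven times as many points as it meets $\supp c_n$. We can therefore choose all of these points continuously, pairwise distinct, and outside of $\supp c_n$. The product $g_n$ of the cycles $(c_n^ix\ \ y_i(x)\ \ y_i'(x))$ belongs to $G_\cP$. The conjugate $c_n'=g_nc_ng_n^{-1}$ is the product of the cycles $(y_0(x)\ y_1(x)\ y_2(x))$, and so it preserves the columns of $\cC_k$. Thus $\theta(c')\in\cT$ by Lemma~\ref{L-bounded}, and $r\theta(c)r=(\theta(g)r)^*\theta(c')(\theta(g)r)\in\cT$.

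Next we decompose $a$ into short pieces. Given $k$ and $n$, join two points of $W_n$ if their $a_n$-orbits meet a common column of $\cC_k$. This graph has degree less than $9n_k$. By freeness $W_n$ can be partitioned into independent clopen sets, and coloring these greedily one after another gives a proper clopen coloring with $9n_k$ colors. The support of the restriction of $a_n$ to a color class meets each column in at most three points. Hence $a$ is a product of $9n_k$ elements of $L$ of length at most $3/n_k$.

Let $d\in N^\omega$ be the conditional expectation of $r$ onto the commutant of $\theta(L)$. It is the $2$-norm limit of the averages of $\theta(c)r\theta(c)^*$ over the finite subgroups of $L$. Put $t=\delta/21$ and $L_t=\{c\in L:\ell(c)<t\}$. We claim that
\begin{equation}\label{E-span}
d\in\overline{\mathrm{span}}\,\{\theta(c)r\theta(c)^*:c\in L_t\}\subseteq L^2(N^\omega).
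\end{equation}
Let $\xi$ be a unit vector orthogonal to this span and let $\eps>0$. Choose a finite subgroup of $L$ over which the average of $r$ is within $\eps$ of $d$. It is contained in a group generated by $m$ elements which arise from partitions of the sets $W_n$ into $m$ possibly empty pieces. Intersecting these pieces with the color classes for a given $k$, we obtain a larger finite group with $9mn_k$ generators, each of length at most $3/n_k$. Let $\E_i$ be the projection on $L^2(N^\omega)$ which averages over conjugation by the powers of the $i$th generator, and consider the polynomial
\[
\varphi_k(\lambda)=\Big\langle\prod_i\big(\E_i+(1-\lambda)(1-\E_i)\big)r,\xi\Big\rangle .
\]
It is bounded by $1$ on the disk $|1-\lambda|\leq1$, and $|\varphi_k(1)-\langle d,\xi\rangle|\leq\eps$. For $0<\lambda<1$ it is the expectation of $\langle\theta(c)r\theta(c)^*,\xi\rangle$ for a random $c$ in which the generators independently receive a uniform exponent with probability $\lambda$ and exponent zero otherwise. By the law of large numbers, if $27m\lambda<t$ then $c\in L_t$ with probability tending to one as $k\to\infty$, and so $\varphi_k(\lambda)\to0$. Vitali's convergence theorem now gives $\varphi_k(1)\to0$. Thus $|\langle d,\xi\rangle|\leq\eps$, which proves \eqref{E-span}.

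We now show by induction on $j\geq0$ that $rd^j\theta(c)r\in\cT$ for all $c\in L_t^{j+1}$. The case $j=0$ follows from \eqref{E-short}. For $j\geq1$ write $c=c_1c_2$ with $c_1\in L_t^2$ and $c_2\in L_t^{j-1}$. As $d$ commutes with $\theta(L)$, \eqref{E-span} shows that $rd^j\theta(c)r=r\theta(c_1)\,d\,d^{j-1}\theta(c_2)r$ lies in the closed span of the elements
\[
\big(r\theta(c_1c')r\big)\big(rd^{j-1}\theta(c'^{-1}c_2)r\big),\qquad c'\in L_t .
\]
These belong to $\cT$ by \eqref{E-short} and the inductive hypothesis.

Since $a$ is a product of elements of $L_t$, we get $rd^j\theta(a)r\in\cT$ for all large $j$. As $0\leq d\leq1$, the element $d$ is a norm limit of linear combinations of its large powers, and so $rd\theta(a)r\in\cT$. It remains to note that $\|1-d\|_2\leq\|1-r\|_2$.
\end{proof}

\begin{proposition}\label{P-zero}
For every partition $\cP$ of $X$ we have $r_\cP=0$.
\end{proposition}

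\begin{proof}
The projection $\sup_\cP r_\cP$ commutes with $\theta(G)$ and so is $0$ or $1$. If it were $1$, then by Lemma~\ref{L-cube} the image of the set of $3$-cycles would be tight, contradicting Lemma~\ref{L-not tight}.
\end{proof}

\section{Localization}

Let $S\subseteq N$ be the von Neumann algebra generated by the elements $\theta(g)s(U)$, where $U$ is clopen and $g\in G_{U^c}$.

\begin{theorem}\label{T-localization}
The map $U\mapsto s(U)$ is a unital Boolean homomorphism, and the unit ball of $S$ is tight.
\end{theorem}

\begin{proof}
For a clopen set $U$ let $f(U)\leq s(U)$ be the decreasing limit of $\bigvee_{C\in\cP}s(C)$ over the partitions $\cP$ of $U$. The limits can all be computed along one cofinal refining sequence of partitions of $X$, whose members are pairwise nested or disjoint. Hence the projections $f(U)$ commute and satisfy $f(U\cup V)=f(U)\vee f(V)$ and $\theta(g)f(U)\theta(g)^*=f(gU)$. They therefore generate an algebra $L^\infty(\Omega)$, where $\Omega$ is the space of closed sets $F\subseteq X$ equipped with a $G$-invariant probability measure and $f(U)$ is the indicator function of $\{F:F\cap U\neq\emptyset\}$. The measure is ergodic by Lemma~\ref{L-nonamenable}(1), and $f(X)=1$ by Proposition~\ref{P-zero}. So by Lemma~\ref{L-closed} either $F=X$ a.s., or $|F|=k$ a.s.\ for some integer $k\geq1$.

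The algebra $L^\infty(\Omega)$ is Abelian and normalized by $\theta(G)$. Thus $b(L^\infty(\Omega))$ is $0$ or $1$, and it is not $0$ by Lemmas~\ref{L-tight}(2) and \ref{L-nonamenable}(3). The unit ball of $L^\infty(\Omega)$ is therefore tight.

We now mark a point of $F$. If $F=X$, choose an invariant Borel probability measure $\mu$ on $X$ and set
\[
D=L^\infty(X,\mu)\rtimes G,\qquad c_g=u_g\otimes1,\qquad j(U)=1_U\otimes1 .
\]
If $|F|=k$, choose a Borel enumeration $F=\{x_1,\dots,x_k\}$ and set $D=M_k(\C)$. Let $j(U)\in D\ot L^\infty(\Omega)$ be the diagonal matrix with entries $1_U(x_i)$, and let $c_g\in D\ot L^\infty(\Omega)$ be the permutation matrix, depending on $F$, which compares the enumeration of $F$ with the one transported from $g^{-1}F$. In both cases $\theta'(g)=c_g(1\otimes\theta(g))$ defines a unitary representation of $G$ in $N'=D\ot N$, and $j$ is a unital Boolean homomorphism satisfying
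\[
\theta'(g)j(U)\theta'(g)^*=j(gU),\qquad j(U)\leq1\otimes f(U).
\]
We grade $N'$ by giving $D$ trivial degree. The set of all $c_g$ is then tight, and so $b(\theta'(G_U))=1\otimes(1-s(U))$ for every clopen $U$.

For a clopen set $C$, let $S_C$ be the von Neumann algebra generated by $\theta'(G_{C^c})j(C)$ and the projections $(1\otimes f(U))j(C)$ for clopen $U\subseteq C^c$. It commutes with $\theta'(G_C)j(C)$, and $b(\theta'(G_C)j(C))=0$ because $j(C)\leq1\otimes s(C)$. Hence $S_C$ is relatively amenable by Lemma~\ref{L-tight}(2). The algebras $\bigoplus_{C\in\cP}S_C$ increase as the partition $\cP$ of $X$ is refined, and so they generate a relatively amenable algebra $S_\infty$. This algebra is normalized by $\theta'(G)$. It contains $1\otimes L^\infty(\Omega)$, since $1\otimes f(U)=j(U)+(1\otimes f(U))j(U^c)$.

Suppose that $q=1-b(S_\infty)$ is nonzero. Applying Lemma~\ref{L-tight}(2) to $S_\infty q$, we obtain a state $\varphi$ on $D\ot\hat N$ which is normal on $N'$ and central for both $S_\infty$ and $\theta'(G)$. Given $g\in G$, write $c_g$ as a finite sum $\sum_id_i\otimes q_i$, where the $d_i$ are unitaries and the $q_i\in L^\infty(\Omega)$ are projections summing to $1$. For $T\in\hat N$ and $T'=\theta(g)T\theta(g)^*$, centrality gives
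\[
\varphi(1\otimes T)=\varphi(c_g(1\otimes T')c_g^*)=\sum_i\varphi(1\otimes q_iT'q_i)=\varphi(1\otimes T').
\]
This contradicts Lemma~\ref{L-nonamenable}(3). The unit ball of $S_\infty$ is thus tight.

In particular $\theta'(G_{C^c})j(C)$ is tight for every clopen $C$, and so
\[
j(C)\leq1\otimes(1-s(C^c))\leq1\otimes(1-f(C^c)).
\]
In other words, if the marked point lies in $C$ then so does all of $F$. This forces $|F|=1$, so that $D=\C$, $\theta'=\theta$, and $j=f$. The display now reads $f(C)\leq1-s(C^c)\leq1-f(C^c)=f(C)$. Hence $s=f$ and $S=S_\infty$.
\end{proof}

\section{Inner amenability and heights}\label{S-heights}

Recall that each $s(U)$ is a field $(s_z(U))_{z\in Z}$ of projections in $\cM$.

\begin{lemma}\label{L-commute}
For a.e.\ $(z,z')\in Z\times Z$ the projections $s_z(U)$ and $s_{z'}(V)$ commute for all clopen $U$ and $V$.
\end{lemma}

\begin{proof}
Form $N^{(2)}=B\ot(L^\infty(Z\times Z)\rtimes H)$ using the diagonal action, and grade it using the first coordinate. It contains two copies of $N$ which agree on $B\ot\sL H$, given by the fields $(z,z')\mapsto a_z$ and $(z,z')\mapsto a_{z'}$. The first embedding preserves degrees. By Lemma~\ref{L-tight}(1), the first copy of $s(U)$ therefore commutes with $\theta(G_U)'\cap N^{(2)}$. This commutant contains the second copy of $s(V)$ whenever $V$ is equal to or disjoint from $U$. The general case follows by additivity.
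\end{proof}

The elements $\int_Es_z(U)\,d\nu(z)$, for Borel $E\subseteq Z$ and clopen $U\subseteq X$, thus generate an Abelian von Neumann subalgebra of $\cM$. Let $Y$ be the Polish space of measurable maps $Z\to X$ modulo $\nu$-null sets, and fix a Borel version of the evaluation $(y,z)\mapsto y(z)$. By Theorem~\ref{T-localization} we can identify this subalgebra with $L^\infty(Y,m)$ for a Borel probability measure $m$ in such a way that, for a.e.\ $z$,
\[
s_z(U)=1_{\{y\,:\,y(z)\in U\}} .
\]
We use this formula to define $s_z(U)$ for all Borel sets $U$. The subalgebra is invariant under $G\times H$, and the action on it is induced by the nonsingular action $(g,h)y=g\circ y\circ h^{-1}$ on $(Y,m)$.

We say that $\nu$ is {\it degenerate} if $s(U)\in B\ot\sL H$ for every clopen $U$. For the rest of this section we assume that $\nu$ is not degenerate.

\begin{lemma}\label{L-distinct}
We have $y(z)\neq y(z')$ for a.e.\ $(y,z,z')$.
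\end{lemma}

\begin{proof}
Let $p_{z,z'}$ be the indicator function of $\{y:y(z)=y(z')\}$. It lies in $\cM^G$ and satisfies $\sigma_h(p_{z,z'})=p_{hz,hz'}$. By Lemma~\ref{L-fixed} it is $H$-fixed, and hence equal to $0$ or $1$, for a.e.\ $(z,z')$. By Lemma~\ref{L-transitive} almost every $H$-orbit in $Z\times Z$ is a $\Gamma\times\Gamma$-orbit, and so the value is a.e.\ constant by ergodicity. If it were $1$, then $s_z(U)$ would be independent of $z$ and hence $H$-fixed, making $\nu$ degenerate.
\end{proof}

\begin{lemma}\label{L-scalar}
For every positive $a\in S'\cap N$ the element $\E(a)\in B\ot\sL H$ is a scalar.
\end{lemma}

\begin{proof}
For clopen $U$ set $\eta(U)=\E(as(U))\geq0$. This is additive in $U$. Writing $g\cdot$ for conjugation by $\theta(g)$, we have $g\cdot\eta(U)=\eta(U)$ for $g\in G_{U^c}$, since $\theta(g)s(U)\in S$. For a partition $\cQ$ of $X$,
\[
\sum_{V\in\cQ}\eta(V)^2=\iint a_z\Big(\sum_{V\in\cQ}s_z(V)s_{z'}(V)\Big)a_{z'}\,d\nu(z)\,d\nu(z').
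\]
By Lemma~\ref{L-distinct} and dominated convergence, $\sum_{V\in\cQ}\|\eta(V)\|_2^2\to0$ along a cofinal refining sequence of partitions.

Let $c$ be a $3$-cycle with base $W$ and let $\cQ$ be a partition of $W$. For distinct $V,V'\in\cQ$, the restriction $c_{V'}$ is the identity on $V$ and agrees with $c$ on $V'$. Therefore
\[
\langle\eta(V),\eta(V')\rangle=\langle c_{V'}\cdot\eta(V),c_{V'}\cdot\eta(V')\rangle=\langle\eta(V),c\cdot\eta(V')\rangle .
\]
Summing over such pairs and using $\langle\eta(V),c\cdot\eta(V)\rangle\geq0$, we get
\[
\|\eta(W)\|_2^2-\sum_{V\in\cQ}\|\eta(V)\|_2^2\leq\langle\eta(W),c\cdot\eta(W)\rangle .
\]
Refining $\cQ$, we deduce that $c\cdot\eta(W)=\eta(W)$.

Now for any $g\in G$ we can partition $X$ into sets $W$ on each of which $g$ either is the identity or agrees with a $3$-cycle with base $W$. In both cases $g\cdot\eta(W)=\eta(W)$. Thus $\E(a)=\eta(X)$ lies in $\cM^G\cap\cM^H=\C$.
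\end{proof}

\begin{lemma}\label{L-orbit}
For a.e.\ $z\in Z$ there is a $\Gamma$-orbit which contains $y(z)$ for $m$-a.e.\ $y$.
\end{lemma}

\begin{proof}
The unit ball of $S$ is tight. By Popa's intertwining theorem \cite{Pop06} there are thus a nonzero row $v=(v_1,\dots,v_n)$ over $N$ and a $*$-homomorphism $\psi:S\to M_n(N_0)$ such that $av=v\psi(a)$ for all $a\in S$. The nonzero positive operator $T=\sum_iv_iev_i^*\in\hat N$ commutes with $S$. So does $a_E=\sum_iv_i1_Ev_i^*\in N$ for each Borel set $E\subseteq Z$, because $1_E$ is central in $N_0$. Let $\chi_E$ be the scalar field given by $E$. Since $e\chi_E=e1_E\leq1_E$ we have $T\chi_E\leq a_E$. As $s(U)$ is central in $S$, Lemma~\ref{L-scalar} gives
\[
\int_Es_z(U)T_z\,d\nu(z)\leq\E(s(U)a_E)=\tau(s(U)a_E)1 .
\]
Write $\tau(s(U)a_E)=\int_E\lambda_z(U)\,d\nu(z)$. For a.e.\ $z$ the function $\lambda_z$ is additive on clopen sets, and so defines a finite Borel measure on $X$, and $s_z(U)T_z\leq\lambda_z(U)1$ for all clopen $U$.

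Consider such a $z$ with $T_z\neq0$, and choose $\eps>0$ so that $q=1_{[\eps,\infty)}(T_z)$ is nonzero. Then $s_z(U)q=0$ whenever $U$ is clopen and $\lambda_z(U)<\eps$. It follows that $q\leq s_z(F)$, where $F$ is the finite set of points of $\lambda_z$-mass at least $\eps$. So the spectral measure $s_z$ has an atom for a nonnull set of $z$. This set is $H$-invariant and hence conull. If $x$ is an atom of $s_z$, then $s_z(\Gamma x)$ is a nonzero projection fixed by $G$ and $H_z$. By Lemma~\ref{L-fixed} it equals $1$ for a.e.\ $z$.
\end{proof}

Write $\cR^\circ=\{(x,\gamma x):x\in X,\ \gamma\neq1_\Gamma\}$ and let $G$ act on this set diagonally.

\begin{lemma}\label{L-mean}
There is no $G$-invariant mean on the Borel subsets of $\cR^\circ$.
\end{lemma}

\begin{proof}
Suppose that there is one. By Lemma~\ref{L-transitive} and compactness, the diagonal action of each element of $\Gamma$ on $X\times X$ is given by elements of $G$ on the members of a finite partition. The mean is therefore $\Gamma$-invariant, and its push-forward under $(x,\gamma x)\mapsto\gamma$ is conjugation invariant. For nontrivial $\gamma$ and $\gamma'$, the bijection $(x,\gamma x)\mapsto(x,\gamma'x)$ between their graphs is likewise given piecewise by finitely many elements of $G$. These graphs thus all have the same mass, which must be zero. The push-forward is then atomless, contradicting the fact that $\Gamma$ is not inner amenable.
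\end{proof}

\begin{proposition}\label{P-atom}
The measure $m$ has an atom.
\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{L-orbit}, for a.e.\ pair $(y,y')$ we have $y\neq y'$ and $y'(z)\in\Gamma y(z)$ for a.e.\ $z$. Let $\kappa_{y,y'}$ be the probability measure on $\cR^\circ$ given by the law of $(y(z),y'(z))$ conditioned on $y(z)\neq y'(z)$. For $t=(g,h)\in G\times H$ we have $\kappa_{ty,ty'}=g_*\kappa_{y,y'}$.

Let $\mathbf z=(z_1,z_2,\dots)$ have law $\nu^{\mathbf N}$, and let $\mathscr F_n(\mathbf z)$ be the partition of $Y$ according to the values $y(z_1),\dots,y(z_n)$. For a.e.\ $\mathbf z$ these partitions are countable modulo $m$-null sets by Lemma~\ref{L-orbit}. They also generate the Borel $\sigma$-algebra modulo null sets, since the law of large numbers recovers each of the quantities $\nu(E\cap y^{-1}(U))$ from the sequence $(z_i,y(z_i))_i$. Let $m_{n,\mathbf z,y}$ be the measure $m$ conditioned on the member of $\mathscr F_n(\mathbf z)$ containing $y$. Define unital positive maps from the bounded Borel functions on $\cR^\circ$ to $L^\infty(Y,m)$ by
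\[
\Psi_n(\varphi)(y)=\iint\kappa_{y,y'}(\varphi)\,dm_{n,\mathbf z,y}(y')\,d\nu^{\mathbf N}(\mathbf z).
\]

Fix $t=(g,h)$ and let $k>0$ be the density of $(t^{-1})_*m$ with respect to $m$. Write $k_{n,\mathbf z}$ for its conditional expectation on $\mathscr F_n(\mathbf z)$. The map $t$ carries $\mathscr F_n(\mathbf z)$ to $\mathscr F_n(h\mathbf z)$, and $h$ preserves $\nu$. Consequently
\[
\Psi_n(\varphi)(ty)=\iint\kappa_{y,y'}(\varphi\circ g)\,\frac{k(y')}{k_{n,\mathbf z}(y)}\,dm_{n,\mathbf z,y}(y')\,d\nu^{\mathbf N}(\mathbf z).
\]
By the martingale theorem, for a.e.\ $\mathbf z$ we have $k_{n,\mathbf z}\to k$ in $L^1(m)$. Hence the quantity $\int|k(y')/k_{n,\mathbf z}(y)-1|\,dm_{n,\mathbf z,y}(y')$, which is at most $2$, tends to zero in measure as a function of $(y,\mathbf z)$. It follows that $\Psi_n(\varphi)\circ t-\Psi_n(\varphi\circ g)\to0$ in $L^1(m)$.

A point-weak$^*$ cluster point $\Psi$ of the maps $\Psi_n$ is thus $G$-equivariant and takes values in $L^\infty(Y,m)^H\subseteq B\ot\sL H$. Since $G$ acts on the latter algebra by inner automorphisms, $\tau\circ\Psi$ is a $G$-invariant mean. This contradicts Lemma~\ref{L-mean}.
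\end{proof}

Write $\theta(g)=\sum_{h\in H}\theta(g)_h\otimes u_h$ with $\theta(g)_h\in B$.

\begin{theorem}\label{T-height}
If $\theta$ is a coupling for which some ergodic invariant measure is not degenerate, then $\inf_{g\in G}\sup_{h\in H}\|\theta(g)_h\|_2>0$.
\end{theorem}

\begin{proof}
Let $y$ be an atom of $m$. For $y'$ in the $G\times H$-orbit of $y$, let $p_{y'}\in\cM$ be the indicator function of $\{y'\}$. The $H$-orbits within this orbit give orthogonal nonzero projections in $\cM^H$ which are permuted transitively by $G$. They have equal trace, and so there are finitely many of them. The invariant state on $\cM^G$ shows in the same way that there are finitely many $G$-orbits.

The alternating subgroup $\fA$ of $H$, being infinite and simple, therefore preserves the set $Gy$. The $H$-stabilizer is constant on this set, and so $\fA$ normalizes $H_y$. Since $\fA$ acts ergodically on $Z$ and $y$ is not essentially constant by Lemma~\ref{L-distinct}, the group $H_y$ does not contain $\fA$. Hence $H_y\cap\fA$ is trivial, so that $H_y$ centralizes $\fA$ and is itself trivial by Lemma~\ref{L-transitive}. The projections $\sigma_h(p_y)$ for $h\in H$ are thus orthogonal, and the canonical trace on $\cM$ satisfies
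\[
\Tr(p_y)=\tau\Big(\sum_{h\in H}\sigma_h(p_y)\Big)\leq1 .
\]
The same holds for every $p_{y'}$.

Let $p$ be the sum of the $p_{y'}$ over a set of representatives for the $H$-orbits. Then $\Tr(p)<\infty$, and for every $g\in G$ there is an $h\in H$ with $\theta(g)p_y\theta(g)^*\leq\sigma_h(p)$. Setting $c=\Tr(p_y)^{1/2}$, this says that $\|p(1\otimes\rho_h^*)\theta(g)p_y\|_{2,\Tr}=c$. Choose a finite set $F\subseteq H$ such that the projection $P=1\otimes1_F$ satisfies $\|p-pP\|_{2,\Tr}<c/4$ and $\|p_y-Pp_y\|_{2,\Tr}<c/4$. Then $\|P(1\otimes\rho_h^*)\theta(g)P\|_{2,\Tr}\geq c/2$. The entries of this $F\times F$ matrix are Fourier coefficients of $\theta(g)$, and so one of them has $2$-norm at least $c/(2|F|)$.
\end{proof}

\section{W$^*$-superrigid alternating groups}

Let $K$ be a countable ICC group, let $Q=\sL K$ with canonical unitaries $v_k$, and suppose that $M:=\sL G$ has been identified with $pQp$ for a nonzero projection $p\in Q$. Let $\Delta:Q\to Q\ot Q$ be the comultiplication $\Delta(v_k)=v_k\otimes v_k$. Choose a unitary $w\in Q\ot Q$ with $w\Delta(p)w^*=1\otimes p$ and define
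\[
\theta:M\to Q\ot M,\qquad\theta(a)=w\Delta(a)w^* .
\]
We abbreviate $\theta(u_g)$ to $\theta(g)$ and take $B=Q$.

\begin{lemma}\label{L-coupling}
The map $\theta$ is a coupling.
\end{lemma}

\begin{proof}
Since $K$ is ICC we have $\Delta(Q)'\cap Q\ot Q=\C$, and hence $\theta(M)'\cap Q\ot M=\C$. Inside $Q\ot\mathcal B(\ell^2K)$ the unitary $\sum_kv_k\otimes1_{\{k\}}$ conjugates $1\otimes Q$ onto $\Delta(Q)$. The relative commutant of $w\Delta(Q)w^*$ in this algebra is therefore a II$_1$ factor, and it contains the operator $p'$ of right multiplication by $p$ in the second leg. Now $\cM=Q\ot\mathcal B(L^2(M))$ is the corner cut out by $\theta(p)p'$. Thus $\cM^G$ is isomorphic to a corner of that factor, and its trace is $H$-invariant by uniqueness.
\end{proof}

\begin{lemma}\label{L-nondegenerate}
Some ergodic invariant measure is not degenerate for $\theta$.
\end{lemma}

\begin{proof}
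We will use two measures, and we index $N$, $s$, and $S$ accordingly. Suppose that all ergodic invariant measures are degenerate, and fix one of them, $\nu$. The expectation of $s_\nu(U)\in Q\ot M$ onto $\theta(M)$ commutes with $\theta(G_UG_{U^c})$, and so it is a scalar $\mu(U)$ by Lemma~\ref{L-transitive}(2). This defines an invariant Borel probability measure $\mu$ on $X$, and $\tau(s_\nu(U)\theta(g))=0$ for all nontrivial $g$. Hence $\theta$ extends to a trace-preserving embedding
\[
\tilde\theta:L^\infty(X,\mu)\rtimes G\to Q\ot M,\qquad\tilde\theta(1_U)=s_\nu(U).
\]
The measure $\mu$ is ergodic because $\theta(M)'\cap Q\ot M=\C$. So it too is degenerate, i.e., $s_\mu(U)\in Q\ot M$ for all clopen $U$.

Consider $\Theta=(\id\otimes\theta)\circ\theta$, with values in the graded algebra $Q\ot N_\nu$. By coassociativity $\Theta=\Ad w'\circ(\Delta\otimes\id)\circ\theta$, where
\[
w'=(1\otimes w)\,(\id\otimes\Delta)(w)\,(\Delta\otimes\id)(w^*)\,(1\otimes1\otimes p)
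\]
is a unitary in $Q\ot Q\ot M$. Since $\Delta\otimes\id:N_\nu\to Q\ot N_\nu$ preserves trace and degrees, Lemma~\ref{L-tight}(1) and Theorem~\ref{T-localization} give
\[
b(\Theta(G_{U^c}))=w'(\Delta\otimes\id)(s_\nu(U))w'^* .
\]
On the other hand, $\id\otimes\tilde\theta:N_\mu\to Q\ot N_\nu$ maps the part of trivial degree into $Q\ot S_\nu$. The unit ball of this algebra is tight by Theorem~\ref{T-localization} and Lemma~\ref{L-tight}(1). Approximating by finite Fourier sums, we see that $\id\otimes\tilde\theta$ sends tight sets to tight sets. Applying this to $\theta(G_{U^c})s_\mu(U)$ yields
\[
(\id\otimes\theta)(s_\mu(U))\leq w'(\Delta\otimes\id)(s_\nu(U))w'^* .
\]
The same inequality for $U^c$ shows that equality holds. Unwinding the definition of $w'$, we obtain
\[
(\id\otimes\Delta)(w^*s_\mu(U)w)=(\Delta\otimes\id)(w^*s_\nu(U)w).
\]
The left side has Fourier support in $\{(k,l,l):k,l\in K\}$ and the right side in $\{(k,k,l):k,l\in K\}$. Therefore $w^*s_\nu(U)w\in\Delta(Q)$, and so $s_\nu(U)\in\theta(M)$. But then $s_\nu(U)=\mu(U)1$, so that $\mu$ only takes the values $0$ and $1$. This is impossible since $\mu$ is atomless.
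\end{proof}

We can now prove the main theorem, for which we repeat the standing assumptions.

\begin{theorem}\label{T-main}
Let $\Gamma$ be a countable nonamenable weakly amenable biexact group, and let $\Gamma\curvearrowright X$ be a free minimal action on the Cantor set which admits an invariant Borel probability measure. Let $G$ be a subgroup of $[[\Gamma\curvearrowright X]]$ containing $\fA(\Gamma,X)$ such that $G/\fA(\Gamma,X)$ is amenable. Suppose that $K$ is a countable ICC group, $p\in\sL K$ a projection, and $\pi:\sL G\to p(\sL K)p$ a $*$-isomorphism. Then $p=1$, and there are an isomorphism $\delta:G\to K$, a character $\chi:G\to\mathbf T$, and a unitary $u\in\sL K$ such that
\[
\pi(u_g)=\chi(g)\,uv_{\delta(g)}u^*\qquad\text{for all }g\in G.
\]
In particular $G$ is W$^*$-superrigid and $\sL G$ has trivial fundamental group.
\end{theorem}

\begin{proof}
Identify $M$ with $pQp$ via $\pi$, and let $\tau$ be the normalized trace of $Q$. By Lemmas~\ref{L-coupling} and \ref{L-nondegenerate} and Theorem~\ref{T-height}, there is a $c>0$ such that for every $g\in G$ there is an $h\in G$ with
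\[
\big\|(\id\otimes\tau)\big(w\Delta(u_g)w^*(1\otimes u_h^*)\big)\big\|_2\geq c .
\]
By Kaplansky density we can replace $w$ here by a fixed finite linear combination of the $v_k\otimes v_l$, at the cost of replacing $c$ by $c/2$. Expanding, we find a $c'>0$ such that for every $g\in G$ there is a contraction $a\in Q$ with
\[
c'\leq\big\|(\id\otimes\tau)\big(\Delta(u_g)(1\otimes a)\big)\big\|_2=\Big(\sum_{k\in K}|\tau(u_gv_k^*)|^2|\tau(v_ka)|^2\Big)^{1/2}\leq\sup_{k\in K}|\tau(u_gv_k^*)| .
\]

Theorem~4.1 of \cite{KV17}, which extends Theorem~3.1 of \cite{IPV13}, states that if a group $\cG$ of unitaries in $pQp$ satisfies such a uniform lower bound, acts weakly mixingly by conjugation on $L^2(pQp)\ominus\C p$, and generates an algebra which does not intertwine into $\sL C_K(k)$ for any nontrivial $k\in K$, then $p=1$ and $\cG$ is unitarily conjugate into $\mathbf TK$. For $\cG=\{u_g:g\in G\}$ the second condition holds because $G$ is ICC. The third holds because $\cG$ generates $pQp$ and the centralizers $C_K(k)$ have infinite index. This produces $u$, $\chi$, and a homomorphism $\delta$, which is bijective since $\pi$ is a trace-preserving isomorphism.

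For the last statement, note that any group $K$ with $\sL K\cong\sL G$ is countable and ICC.
\end{proof}

\begin{corollary}\label{C-coe}
Let $\alpha$ be an action as in Theorem~\ref{T-main}, and let $\beta$ be any topologically free minimal action of a countable group on the Cantor set. Then the following are equivalent:
\begin{enumerate}
\item $\sL\fA(\alpha)\cong\sL\fA(\beta)$,
\item $C^*_\lambda(\fA(\alpha))\cong C^*_\lambda(\fA(\beta))$,
\item $\alpha$ and $\beta$ are continuously orbit equivalent.
\end{enumerate}
\end{corollary}

\begin{proof}
Condition (3) is equivalent to $\fA(\alpha)\cong\fA(\beta)$ (see Theorem~2.4 of \cite{KT23}). It therefore implies (2), and it follows from (1) by Theorem~\ref{T-main}. The simple group $\fA(\alpha)$ is nonamenable, since it has the same orbits as a free p.m.p.\ action of $\Gamma$. Its reduced C$^*$-algebra thus has a unique tracial state \cite{BKKO17}, and so (2) implies (1).
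\end{proof}

A continuous orbit equivalence preserves invariant measures. By Gaboriau's theorem on cost \cite{Gab00}, free minimal Cantor actions of $F_m$ and $F_n$ which admit invariant probability measures consequently have nonisomorphic factors $\sL\fA(\alpha)$ whenever $2\leq m<n$.

To obtain finitely generated examples we use the standard coding of odometers by Toeplitz subshifts \cite{CP08}.

\begin{corollary}\label{C-subshifts}
Let $\Gamma$ be a residually finite nonelementary hyperbolic group. Then there are continuum many free minimal subshift actions of $\Gamma$ whose alternating groups are finitely generated, simple, W$^*$-superrigid, and pairwise nonisomorphic.
\end{corollary}

\begin{proof}
Let $\bar\Gamma$ be the profinite completion and $\bar\Gamma=K_0\supsetneq K_1\supsetneq\cdots$ a neighborhood basis of the identity consisting of open subgroups. Choose a nonempty proper clopen subset of each $K_n\setminus K_{n+1}$ and let $O$ be their union. This is a regular open set whose boundary consists of the identity, and its Haar measure can be made to take continuum many values. Let $X$ be the Stone space of the Boolean algebra of regular open sets generated by the left $\Gamma$-translates of $O$. The action of $\Gamma$ on $X$ is a subshift, and it is minimal because finitely many translates of any nonempty open set cover $\bar\Gamma$.

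For distinct $k,k'\in\bar\Gamma$ the regular open sets $Ok^{-1}$ and $Ok'^{-1}$ are distinct, and so some translate of $O$ contains one of the two points while its closure misses the other. Taking limits of ultrafilters thus defines a factor map $X\to\bar\Gamma$ which is one-to-one over the complement of $\Gamma$. The action on $X$ is therefore free, and Haar measure induces its unique invariant Borel probability measure. The set of measures of clopen sets is a countable invariant of continuous orbit equivalence, and it contains the Haar measure of $O$. We thus get continuum many inequivalent actions, to which Theorem~\ref{T-main} and Corollary~\ref{C-coe} apply.
\end{proof}

The argument in Section~\ref{S-heights} uses no property of $\Gamma$ beyond Theorem~\ref{T-localization} and the failure of inner amenability, while for amenable $\Gamma$ the conclusion of Theorem~\ref{T-main} is false by \cite{KP23}.

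\begin{question}
Does Theorem~\ref{T-main} hold for every countably infinite group $\Gamma$ which is not inner amenable?
\end{question}

\end{document}
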